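\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\sfA}{{\mathsf A}}
\newcommand{\sfD}{{\mathsf D}}
\newcommand{\sfE}{{\mathsf E}}
\newcommand{\qf}{{\mathrm{qf}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\demph}[1]{{\sl #1}}

\title{Weyl groups and Galois groups of Schubert and Fano problems}
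\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the primitive permutation groups that occur as Galois groups in a large class
of enumerative problems over $\C$. The class contains the zeros of general sections of
globally generated, completely reducible homogeneous bundles on all flag varieties, as well
as all Schubert problems on Grassmannians and spinor varieties. The groups are the symmetric
groups acting on subsets, the Weyl groups of type $\sfD_n$ acting on half-spin weights for
$n$ odd, and the group of the 27 lines. Every imprimitive group in the class has as a
quotient a Weyl group acting on a minuscule orbit. It follows that every doubly transitive
group in the class is the full symmetric group, which completes the determination of the
Galois groups of Fano problems. The proof represents solutions by algebraic cycles on a
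hyperplane section of the dual variety of a branch divisor and applies the
Picard--Lefschetz formula.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}

Many problems in enumerative geometry ask for the points of a flag variety that satisfy
general conditions. In a \demph{Schubert problem} we seek linear spaces having given
incidences with general flags, and in a \demph{Fano problem} we seek linear spaces lying on
general hypersurfaces. Moving the conditions around loops permutes the solutions, and these
permutations form the \demph{Galois group} of the problem.

Consider the two lines $m_1,m_2$ that meet four general lines in $\P^3$. The given lines are
four points of the Pl\"ucker quadric in $\P^5$. Their span cuts this quadric in a surface,
namely the set $m_1\times m_2$ of lines meeting both solutions. The solutions thus
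correspond to the two classes of lines on a quadric surface. When the solutions collide, the
surface acquires a node, and the reflection in its vanishing cycle exchanges the two classes.
The 27 lines on a cubic surface behave in the same way. They are cycles on a surface, nodal
degenerations give reflections, and these generate the Weyl group $W(\sfE_6)$. We will show
that this mechanism is present in great generality, even when no such surface is in sight.

Galois groups of enumerative problems go back to Jordan~\cite{J1870}. Harris~\cite{Ha79}
treated them as monodromy groups and proved that several are symmetric, by establishing
double transitivity and exhibiting a transposition. Vakil~\cite{Va06} showed that many
Schubert Galois groups contain the alternating group and, following Derksen, found others
that are symmetric groups acting on subsets. Brooks, Mart\'in del Campo, and
Sottile~\cite{BMS12,BMS15} proved that the group of every Schubert problem of lines contains
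the alternating group, and they conjectured that it is symmetric. Sottile and
White~\cite{SW15} proved double transitivity for special Schubert problems and for problems
on $\Gr(3,n)$, and Liao and Rybnikov~\cite{LR25} found further groups that are at least
alternating. Mart\'in del Campo, Sottile, and Williams~\cite{MSW} studied $\Gr(4,9)$ and
observed that each known Schubert Galois group is symmetric or else is not doubly transitive.

For Fano problems, Hashimoto and Kadets~\cite{HK} used the classification of finite simple
groups to show that the Galois group is at least alternating, except for cubic surfaces and
intersections of two quadrics. They expected it to be symmetric, and Yahl~\cite{Ya} verified
this by computer for problems with fewer than $75{,}000$ solutions. The survey~\cite{SY}
describes these results and the central open question, which is to find the permutation
groups that can occur.

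We work over $\C$ and consider three classes of problems. In each, the codimensions of the
conditions add up to the dimension of the ambient flag variety.
\begin{enumerate}
\item[(A)] Find the zeros of a general section of a globally generated, completely reducible
  homogeneous vector bundle on a flag variety $G/P$ of any Lie type.
\item[(B)] Find the partial flags in $\C^n$ satisfying conditions that each involve one
  member of the flag. A condition is either a Schubert condition with respect to its own
  general flag, or the condition of lying on a general projective hypersurface of given
  degree.
\item[(C)] Solve a Schubert problem on the spinor variety $\OG(n,2n)$, with respect to
  general isotropic flags in $\C^{2n}$.
\end{enumerate}
Fano problems lie in both (A) and (B). Schubert problems on Grassmannians lie in (B).

\begin{theorem}\label{Th:Weyl}
 Let $\Gamma$ be the Galois group of a problem in class {\rm(A)}, {\rm(B)}, or {\rm(C)} with
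 at least two solutions. Then $\Gamma$ is generated by involutions. It has a normal subgroup
 $\Gamma_0$ such that $\Gamma/\Gamma_0$, acting on the $\Gamma_0$-orbits of solutions, is the
 Weyl group of an irreducible simply laced root system acting on a minuscule orbit.
 Conversely, each such action of a Weyl group is the Galois group of a problem in
 class {\rm(A)}.
\end{theorem}

This solves the inverse Galois problem for primitive groups.

\begin{theorem}\label{Th:Primitive}
 The primitive Galois groups of the problems in Theorem~\ref{Th:Weyl} are exactly
 \begin{enumerate}
  \item the symmetric group $\calS_n$ acting on $k$-subsets, where $n\geq2$ and either $k=1$
    or $1<k<n/2$,
  \item $W(\sfD_n)$ acting on $2^{n-1}$ half-spin weights, where $n\geq5$ is odd, and
  \item $W(\sfE_6)$ acting on $27$ points.
 \end{enumerate}
 In particular, if the Galois group of such a problem is doubly transitive, then it is the
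 full symmetric group.
\end{theorem}

Thus the second step of Harris' method, the search for a transposition, is never needed for
these problems.

\begin{corollary}\label{C:Fano}
 Suppose that a general complete intersection of hypersurfaces of degrees at least two in
 $\P^n$ contains a finite, nonzero number of $r$-planes. Unless it is a cubic surface or an
 intersection of two quadrics, the Galois group of these $r$-planes is the full symmetric
 group.
\end{corollary}

The excluded problems have groups $W(\sfE_6)$ and $W(\sfD_{2r+3})$~\cite{Ha79,HK}, so the
Galois group of every complex Fano problem is now known. In Section~\ref{S:four} we also
obtain symmetric groups for lines on complete intersections that satisfy Schubert conditions,
and for a family of special Schubert problems on spinor varieties.

To prove Theorem~\ref{Th:Weyl}, we present each problem as a branched cover of a vector
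space which is swept out by linear spaces. An instance of the problem then determines a
hyperplane section of the dual variety of a branch divisor. A dimension count shows that this
section has even dimension and that each solution determines an algebraic cycle of half that
dimension. When solutions collide, their cycles pass through a node and meet its vanishing
cycle once. The vanishing cycles form the root system, and the cycles of the solutions give
the minuscule weights. We do not use the classification of finite simple groups.

Some restriction on the problems is necessary. The groups of the 9 flexes of a plane cubic
and of the 28 bitangents of a plane quartic are doubly transitive but not
symmetric~\cite{Ha79}. We do not treat Schubert problems on Lagrangian Grassmannians or
arbitrary Schubert conditions on flag manifolds, and we do not determine $\Gamma_0$ when
$\Gamma$ is imprimitive.

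%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{S:one}

\subsection{Galois groups and branch divisors}\label{SS:covers}

The Galois group of a dominant map $I\to B$ of irreducible varieties of equal dimension is
the Galois group of the normal closure of $\C(I)/\C(B)$. It equals the monodromy group of a
general fiber~\cite{Ha79}. As a permutation group, it is unchanged by birational
modifications, and by pulling back along a dominant map $B'\to B$ of irreducible varieties
with irreducible general fiber. For an enumerative problem, $B$ is the space of data and $I$
is the incidence variety.

Let $E$ be a vector space. A \demph{cover} of $E$ is a finite surjection $\pi\colon X\to E$
with $X$ normal and irreducible. A dominant, generically finite map $I\to E$ with $I$
irreducible determines a cover, the normalization of $E$ in $\C(I)$. When $I$ is normal, the
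open set $I^\qf$ on which the map is quasi-finite is an open subset of $X$, by Zariski's Main
Theorem. If $I\to E$ is also proper, then it is finite outside a subset of $E$ of codimension
two, and so $I^\qf$ meets every prime divisor of $X$.

A \demph{ramification divisor} is a prime divisor of $X$ with ramification index at least
two. Its image in $E$ is a \demph{branch divisor}. Over a general point of a branch divisor,
$X$ is smooth and $\pi$ has the local form $(u,w)\mapsto(u^k,w)$, where $k$ is the
ramification index.

Let $E^\circ\subset E$ be a dense open set over which $\pi$ is \'etale. A \demph{meridian}
about an irreducible hypersurface $D$ is a based loop in $E^\circ$ that approaches a general
point of $D$, circles $D$ once positively, and returns along the same path. Meridians about
$D$ are conjugate in $\pi_1(E^\circ)$. As $E$ is simply connected, $\pi_1(E^\circ)$ is
generated by meridians. Hence the Galois group is generated by meridians about branch
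divisors.

\subsection{Dual varieties and vanishing cycles}\label{SS:dual}

Let $D\subset E$ be an irreducible hypersurface that is a cone. Its \demph{conormal variety}
$N_D\subset E\times E^*$ is the closure of the set of pairs $(M,\xi)$ with $M$ a smooth point
of $D$ and $\xi\perp T_MD$. It is irreducible of dimension $\dim E$. The \demph{dual cone}
$S_D$ is the closure of its image in $E^*$. By biduality~\cite[Ch.~1]{GKZ}, $N_D$ is also the
closure of the set of pairs $(M,\xi)$ with $\xi$ a smooth point of $S_D$ and
$M\perp T_\xi S_D$. In particular, $S_D$ determines $D$.

Suppose that $\dim S_D=2e+2$. Let $\nu\colon\Sigma\to\P(S_D)$ be a projective resolution of
singularities that is an isomorphism over the smooth locus, and for $M\in E$ set
\[
   H_M\ :=\ \{z\in\Sigma\mid \langle\nu(z),M\rangle=0\}\,.
\]
For general $M$ this is smooth of dimension $2e$. Write $(\cdot\,,\cdot)$ for $(-1)^e$ times
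the intersection form on $H_{2e}(H_M,\R)$.

\begin{proposition}\label{P:PL}
 \begin{enumerate}
 \item If $D'$ is an irreducible conical hypersurface with $S_{D'}\not\subset S_D$, then
   meridians about $D'$ act trivially on $H_{2e}(H_M,\R)$.
 \item For general $(M_0,\xi)\in N_D$, the only singularity of $H_{M_0}$ is an ordinary
   double point at $[\xi]$. A meridian about $D$ acts by $v\mapsto v-(v,\delta)\delta$,
   where its vanishing cycle $\delta$ is an integral class with $(\delta,\delta)=2$.
 \end{enumerate}
\end{proposition}

\begin{proof}
 The variety $\{(z,M)\mid z\in H_M\}$ is a vector bundle over $\Sigma$ and is proper over
 $E$. At a critical point $(z,M)$ of its map to $E$, the differential has image
 $\nu(z)^\perp$. When $M$ is a general point of a hypersurface $D'$, this image contains
 $T_MD'$, by generic smoothness applied to a stratification of the preimage of $D'$. So
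 $\nu(z)$ must be the conormal line of $D'$ at $M$. In (1) there are therefore no critical
 points over $M$, and the family is topologically trivial near $M$.

 In (2), the only critical point is $[\xi]$. The projectivized conormal variety maps
 birationally to $\P(D)$, so this map is an immersion at a general point. The kernel of its
 differential is the null space of the Hessian of $M_0$ on $\P(S_D)$ at $[\xi]$. Thus the
 Hessian is nondegenerate. The rest is the Picard--Lefschetz formula~\cite[Thm.~3.16]{Vo}.
\end{proof}

We will need the vanishing cycle explicitly. Put $M_t:=M_0+tM_1$ with $M_1$ general. Near
$[\xi]$ we have $H_{M_t}=\{q=t\}$, where $q:=-M_0/M_1$. In suitable coordinates centered at
$[\xi]$,
\begin{equation}\label{Eq:Morse}
   q\ =\ z_0^2+\dotsb+z_{2e}^2\,.
\end{equation}
When $t=u^2$ is small, $\delta$ is represented by $u$ times the unit sphere of $\R^{2e+1}$.

\subsection{Minuscule orbits}\label{SS:minuscule}

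Let $\Phi$ be an irreducible simply laced root system, with roots of squared length $2$ and
Weyl group $W$. A nonzero vector in the span of $\Phi$ is \demph{minuscule} if its inner
product with each root is $0$ or $\pm1$. Up to automorphisms of $\Phi$, the $W$-orbits of
minuscule vectors are the following~\cite[Ch.~VIII, \S7.3]{Bo}. In type $\sfA_{n-1}$ they are
the $k$-subsets of an $n$-set, for $1\leq k\leq n/2$. In type $\sfD_n$ they are the $2n$
vectors $\pm e_i$ and the $2^{n-1}$ half-spin weights. Types $\sfE_6$ and $\sfE_7$ have orbits
of sizes $27$ and $56$, and $\sfE_8$ has none.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reflections}\label{S:two}

In a Fano problem, the data having a given solution form a linear space. The following
definition isolates the properties of this family of linear spaces that we use. It allows
many linear spaces for each solution, which is needed for spinor varieties.

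\begin{definition}\label{D:ruling}
 A \demph{ruling} of a cover $\pi\colon X\to E$ consists of a smooth irreducible variety $Y$,
 a vector subbundle $\{E_y\}_{y\in Y}$ of $Y\times E$, a dense open subset $Z$ of its total
 space, and a smooth morphism $\gamma\colon Z\to X$ with connected fibers such that
 $\pi\gamma(y,M)=M$. We require the following.
 \begin{enumerate}
  \item[(R1)] For each $\xi\in E^*$, the scheme $Y_\xi:=\{y\in Y\mid\xi\in E_y^\perp\}$ is
    smooth and connected.
  \item[(R2)] For each ramification divisor $R\subset X$, the map $\gamma^{-1}(R)\to Y$ is
    dominant.
 \end{enumerate}
 Here $Y_\xi$ and the fibers of $\gamma$ may be empty. A cover with a ruling is
 \demph{ruled}.
\end{definition}

\begin{proposition}\label{P:ruled}
 The Galois group of a problem in class {\rm(A)}, {\rm(B)}, or {\rm(C)} with at least two
 solutions is the Galois group of a ruled cover.
\end{proposition}

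The heart of the argument is the next lemma.

\begin{lemma}\label{L:key}
 Let $D$ be a branch divisor of a ruled cover $\pi\colon X\to E$. Then $D$ is a cone,
 $\dim S_D=2e+2$ for some $e\geq0$, and each ramification divisor over $D$ has index two. For
 general $M\in E$ there is a monodromy-equivariant map
 \[
    c\ \colon\ \pi^{-1}(M)\ \longrightarrow\ H_{2e}(H_M,\R)
 \]
 such that $(c(a),\delta)=\pm1$ whenever a meridian about $D$ with vanishing cycle $\delta$
 moves $a$.
\end{lemma}

We first deduce the theorems. Lemma~\ref{L:key} is proved in the remainder of this section,
and Proposition~\ref{P:ruled} in Section~\ref{S:three}. The passage from a finite set of
vanishing cycles to a root system is classical for Lefschetz pencils; see~\cite[\S4.4]{De}
and~\cite{Lv}.

\begin{proof}[Proof of Theorem~\ref{Th:Weyl}]
 By Proposition~\ref{P:ruled}, $\Gamma$ is the Galois group of a ruled cover. It is generated
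 by meridians about branch divisors, which act as involutions by Lemma~\ref{L:key}. As
 $\Gamma\neq1$, there is a branch divisor. Choose one, $D$, for which $\dim S_D$ is least.
 By biduality, $S_{D'}\not\subset S_D$ for every other branch divisor $D'$.

 Let $L$ be the span of the classes $c(a)$ attached to $D$. Monodromy acts on $L$ through
 $\Gamma$. Let $\Gamma_0$ be the kernel and $W$ the image of $\Gamma\to GL(L)$. Let $\Phi$ be
 the set of vanishing cycles, with both signs, of meridians about $D$. If such a meridian
 $\sigma$ has vanishing cycle $\delta$, then
 \[
    c(\sigma a)\ =\ c(a)-(c(a),\delta)\,\delta\,.
 \]
 Together with Lemma~\ref{L:key}, this gives
 \begin{equation}\label{Eq:pairing}
   (c(a),\delta)=0\ \mbox{ if }\ \sigma a=a\,,\qquad
   (c(a),\delta)=\pm1\ \mbox{ if }\ \sigma a\neq a\,.
 \end{equation}
 Since $\sigma$ moves some solution, $\delta\in L$. By Proposition~\ref{P:PL}, the finite
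 group $W$ is generated by the reflections $s_\delta\colon v\mapsto v-(v,\delta)\delta$ for
 $\delta\in\Phi$. Meridians about $D$ are conjugate and $s_\delta\delta=-\delta$, so $\Phi$
 is a single $W$-orbit.

 Choose a $W$-invariant inner product $b$ on $L$ with $b(\delta,\delta)=2$ for
 $\delta\in\Phi$. Each $s_\delta$ preserves $b$, fixes a hyperplane, and negates $\delta$.
 Hence $(v,\delta)=b(v,\delta)$ for all $v\in L$. The numbers $(\delta',\delta)$ are
 integers, so $\Phi$ is a simply laced root system with Weyl group $W$. It is irreducible
 because $W$ is transitive on it.

 Let $\omega(a)$ be the $b$-orthogonal projection of $c(a)$ to the span of $\Phi$.
 By~\eqref{Eq:pairing} and the transitivity of $\Gamma$, the map $\omega$ is an equivariant
 surjection onto a minuscule orbit. The stabilizer of $\omega(a)$ in $W$ is generated by the
 reflections that it contains. By~\eqref{Eq:pairing}, each of these is the image of a
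 meridian that fixes $a$. So if $g\in\Gamma$ and $\omega(ga)=\omega(a)$, then $g$ is congruent
 modulo $\Gamma_0$ to an element fixing $a$. Thus the fibers of $\omega$ are the
 $\Gamma_0$-orbits.

 For the converse, let $G$ be simple and simply laced, and let $P$ be the parabolic subgroup
 of a minuscule weight. The tangent bundle of $G/P$ is irreducible and its space of sections
 is $\mathfrak g$. The zeros of a regular semisimple element are the fixed points of its
 maximal torus $T$, which form the minuscule orbit $W/W_P$. The monodromy group is all of
 $W$, as $G/T\times\mathfrak t^{\rm reg}$ is a connected $W$-cover of the regular semisimple
 locus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Primitive}]
 A nontrivial normal subgroup of a primitive group is transitive. As a minuscule orbit has at
 least two elements, $\Gamma_0=1$ when $\Gamma$ is primitive. It remains to inspect the list
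 in Subsection~\ref{SS:minuscule}. An orbit that has more than two elements and is stable
 under $-1$ has blocks $\{\pm\omega\}$. This excludes $k=n/2>1$ in type $\sfA_{n-1}$, the
 vectors $\pm e_i$, the half-spin weights for $n$ even, and $\sfE_7$.

 The other actions are primitive. Indeed, $\calS_k\times\calS_{n-k}$ is maximal in $\calS_n$
 for $k<n/2$. The group $W(\sfD_n)$ acts as an affine group on the vectors of even weight in
 $\mathbb F_2^n$, which form an irreducible $\calS_n$-module when $n$ is odd. The stabilizer
 of a point in $W(\sfE_6)$ has orbits of sizes $1$, $10$, and $16$, and neither $11$ nor $17$
 divides $27$. Finally, inner products of distinct vectors take more than one value in each of
 these orbits, except when $k=1$. So only the natural action of $\calS_n$ is doubly
 transitive.
\end{proof}

\subsection{The cycles of Lemma~\ref{L:key}}\label{SS:cycles}

Put $\varphi:=\pi\gamma$, $p:=\dim Y$, and $r:=\dim E_y^\perp$. The nonempty fibers of
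$\gamma$ have dimension $p-r$. As in the Cayley trick for discriminants of vector
bundles~\cite{ALS,GKZ}, consider the annihilator bundle
\[
   Z^\vee\ :=\ \{(y,\xi)\mid\xi\in E_y^\perp\}\,,\qquad \rho\colon Z^\vee\to E^*\,.
\]
It is smooth of dimension $p+r$, and the scheme-theoretic fibers of $\rho$ are the $Y_\xi$.
Note that $\im d\varphi\supset E_y$ and $\im d\rho\supset E_y^\perp$. Given a path $y(t)$
with lifts $M(t)\in E_{y(t)}$ and $\xi(t)\in E_{y(t)}^\perp$, differentiation gives
$\langle\dot\xi,M\rangle+\langle\xi,\dot M\rangle=0$. So for $(y,M)\in Z$ and $\xi\in E^*$,
\begin{equation}\label{Eq:duality}
   \xi\perp\im d\varphi_{(y,M)}\quad\Longleftrightarrow\quad
   (y,\xi)\in Z^\vee\ \mbox{ and }\ M\perp\im d\rho_{(y,\xi)}\,.
\end{equation}
Let $\calK$ be the set of triples $(y,M,\xi)$ with $(y,M)\in Z$ that satisfy these
conditions.

Let $M$ be a general point of $D$ and $\xi\neq0$ a conormal vector there. At a point of
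$\pi^{-1}(M)$, the image of $d\pi$ is $\xi^\perp$ if the point lies on a ramification
divisor, and is $E$ otherwise. So the fiber of $\calK$ over $(M,\xi)$ is the set
\begin{equation}\label{Eq:fiber}
   \coprod_x\ \gamma^{-1}(x)\,,
\end{equation}
where $x$ runs over the ramified points of $\pi^{-1}(M)$. Each term is nonempty, as the open
set $\gamma(Z)$ meets every ramification divisor. In particular $M\in E_y$ and
$\xi\in E_y^\perp$ for some $y$, so that $\langle\xi,M\rangle=0$. Thus the Euler vector field
is tangent to $D$, and $D$ is a cone.

Write $S:=S_D$. We have just seen that $Y_\xi\neq\varnothing$ for general $\xi\in S$. Choose
a smooth dense open set $S^\circ\subset S\smallsetminus\{0\}$, stable under scaling, over
which $\calC^\circ:=Z^\vee\times_{E^*}S^\circ$ is flat and surjective. By (R1), $\calC^\circ$
is irreducible and is smooth over $S^\circ$, of some relative dimension $m$. Along
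$\calC^\circ$ the kernel of $d\rho$ is $T_yY_\xi$, so $d\rho$ has constant rank $p+r-m$, and
its image contains $T_\xi S$.

By~\eqref{Eq:duality}, the part $\calK^\circ$ of $\calK$ lying over $S^\circ$ is an open
subset of a vector bundle of rank $\dim E-(p+r-m)$ over $\calC^\circ$. It is therefore smooth
and irreducible. It maps to $N_D$ by biduality. By~\eqref{Eq:fiber} this map is dominant, and
its general fiber has pure dimension $p-r$. Computing $\dim\calK^\circ$ in two ways gives
\[
   (\dim S+m)+\dim E-(p+r-m)\ =\ \dim E+(p-r)\,.
\]
Hence $\dim S=2(p-m)$. As $\dim S>0$, this is $2e+2$ with $e:=p-m-1\geq0$.

By (R2), $\calK^\circ$ dominates $Y$, and so does $\calC^\circ$. Let
$\calC\subset Y\times\Sigma$ be the closure of $\calC^\circ/\C^*$, which it contains as an
open subset. Let $Y^\circ\subset Y$ be a dense open set over which $\calC$ is flat. For
$y\in Y^\circ$, the fiber $C_y\subset\Sigma$ has pure dimension
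\[
   (2e+1)+m-p\ =\ e\,.
\]
Since $\nu(C_y)\subset\P(E_y^\perp)$, it is a cycle on $H_M$ whenever $M\in E_y$.

Shrink $E^\circ$ so that the $H_M$ form a smooth family over it, and so that each point
$a\in\pi^{-1}(E^\circ)$ has the form $\gamma(y,M)$ with $y\in Y^\circ$. Define
\[
   c(a)\ :=\ [C_y]\ \in\ H_{2e}(H_M,\R)\,.
\]
The classes of a flat family of cycles are locally constant. The possible $y$ form an open
subset of the irreducible variety $\gamma^{-1}(a)$, so $c(a)$ does not depend on $y$. As
$\gamma$ has local analytic sections, $c$ is a map of local systems on $E^\circ$. That is,
$c$ is monodromy-equivariant.

\subsection{The intersection numbers of Lemma~\ref{L:key}}

Fix a general $(M_0,\xi)\in N_D$, a point $x\in\pi^{-1}(M_0)$ with ramification index
$k\geq2$, and a general point $(y,M_0)$ of $\gamma^{-1}(x)$. A proper closed subset of
$\calK^\circ$ contains no component of the general fiber~\eqref{Eq:fiber}. We may therefore
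assume that $y\in Y^\circ$, that $\calC^\circ\to Y$ is smooth at $(y,\xi)$, and that
$\calK^\circ\to N_D$ is smooth at $(y,M_0,\xi)$.

At points $(y',\xi')$ of $\calC^\circ$ near $(y,\xi)$, the tangent space of $Z^\vee$ is then
spanned by that of $\calC^\circ$ and the fiber $E_{y'}^\perp$. Consequently
\[
   \im d\rho_{(y',\xi')}\ =\ E_{y'}^\perp+T_{\xi'}S\,.
\]
So $\calK^\circ$ is locally the subscheme of $\calC^\circ\times E$ defined by $M\in E_{y'}$
and $M\perp T_{\xi'}S$. Its fiber over $(M_0,\xi)$ is thus, near $y$, the scheme
$Y_\xi\cap\varphi^{-1}(M_0)$. This fiber is smooth at $y$ and is supported on
$\gamma^{-1}(x)$. Regarding $\ker d\varphi$ as a subspace of $T_yY$, we obtain
\begin{equation}\label{Eq:transverse}
   T_yY_\xi\cap\ker d\varphi\ =\ \ker d\gamma\,.
\end{equation}

Let $M_t$ be the line from Subsection~\ref{SS:dual}. Its preimage in $X$ near $x$ is a smooth
curve with a coordinate $u$ such that $t=u^k$. Lift this curve through $\gamma$ to an arc
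$(y(u),M_{u^k})$ with $y(0)=y$. The velocity $\dot y$ at $u=0$ lies in $\ker d\varphi$, as
$k\geq2$, but not in $\ker d\gamma$. By~\eqref{Eq:transverse}, $\dot y\notin T_yY_\xi$.

Use the coordinates~\eqref{Eq:Morse} on $\Sigma$. Since $\calC\to Y$ is smooth at
$(y,[\xi])$, near the origin the cycles $C_{y(u)}$ are reduced and are parametrized by a
holomorphic map
\[
   z(w,u)\ =\ Aw+u\beta+(\mbox{terms of order at least }2)\,,\qquad w\in\C^e\,,
\]
with $A$ injective. Put $\Lambda:=\im A$. If $\beta=Aw_0$, then the arc
$(y(u),z(-uw_0,u))$ in $\calC$ has velocity $(\dot y,0)$. Then $\dot y$ is tangent to the
fiber $Y_\xi$ of $\calC\to\Sigma$, a contradiction. So $\Lambda+\C\beta$ has dimension $e+1$
and cannot be isotropic for the nondegenerate form $q$ on $\C^{2e+1}$. On the other hand,
$C_{y(u)}\subset H_{M_{u^k}}$ gives $q(z(w,u))=u^k$. Comparing quadratic terms shows that
\[
   k=2\qquad\mbox{and}\qquad q(Aw+u\beta)\ =\ u^2\,.
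\]

Thus $\Lambda$ is isotropic, $\beta\in\Lambda^\perp$, and $q(\beta)=1$. An isotropic subspace
has no nonzero real vectors, so $\Lambda+\overline\Lambda$ has dimension $2e$. Let $v$ be a
real unit vector orthogonal to it. Then $\Lambda^\perp=\Lambda\oplus\C v$, and after choosing
the sign of $v$ we have $\beta+\Lambda=v+\Lambda$. This affine space meets the real unit
sphere only at $v$. The intersection is transverse in $\{q=1\}$, as the two tangent spaces
have real dimension $2e$ and meet in $0$.

As $u\to0$, the maps $w\mapsto u^{-1}z(uw,u)$ into $\{q=1\}$ converge with their derivatives,
uniformly on compact sets, to $w\mapsto Aw+\beta$. Since $A$ is injective, points $z(w,u)$ of
norm $|u|$ have $|w|=O(|u|)$. So for small $u\neq0$, the cycle $C_{y(u)}$ meets the vanishing
sphere in exactly one point, transversally. Hence $(c(a),\delta)=\pm1$ for
$a=\gamma(y(u),M_{u^2})$.

Every solution moved by a small loop around $t=0$ arises in this way from some ramified point
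$x$. Every meridian about $D$ is conjugate to this loop, and $c$ is equivariant. This
completes the proof of Lemma~\ref{L:key}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Enumerative problems as ruled covers}\label{S:three}

We prove Proposition~\ref{P:ruled}. For classes (A) and (B), we will find a connected group
that acts linearly on $E$ and transitively on a projective variety $Y$, such that the
incidence variety $I$ is the total space of an invariant subbundle of $Y\times E$. Then
$I\to E$ is proper. We take $Z:=I^\qf$, with $\gamma$ its inclusion into $X$. Each
ramification divisor meets $Z$ and is invariant, so (R2) holds. For these classes it will
thus suffice to check (R1).

\subsection{Homogeneous bundles}

Let $\calE=\bigoplus_j\calE_j$ be a sum of globally generated irreducible homogeneous bundles
on $Y=G/P$, with $G$ semisimple and simply connected. Put $E:=H^0(Y,\calE)$, and let $E_y$
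consist of the sections vanishing at $y$. By the Borel--Weil Theorem, each
$V_j:=H^0(Y,\calE_j)^*$ is an irreducible $G$-module.

Choose a maximal compact subgroup $G_c$ and invariant Hermitian products on the $V_j$. Choose
$h\in\sqrt{-1}\,\mathfrak g_c$ such that $\mathfrak p$ is the sum of the nonnegative
eigenspaces of $\operatorname{ad}h$. For $y=gP$ with $g\in G_c$, put
$h_y:=\operatorname{Ad}(g)h$. The dual of the fiber of $\calE_j$ at $y$ is an irreducible
submodule of $V_j$ for the stabilizer of $y$. It is therefore the eigenspace of $h_y$ for its
largest eigenvalue $\mu_j$. Given $\xi=(\xi_j)\in E^*$, set
\[
   \psi(y)\ :=\ \sum_j\bigl\langle(\mu_j-h_y)\xi_j\,,\,\xi_j\bigr\rangle\,.
\]
This function is nonnegative, its zero set is $Y_\xi$, and it is at most a constant times
$\operatorname{dist}(\xi,E_y^\perp)^2$.

Up to an additive constant, $\psi$ is a real linear function of $h_y$, that is, a component
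of the moment map of $G_c$ on $Y$. Such a function is Morse--Bott and has connected level
sets~\cite[\S2]{At}. So $\psi^{-1}(0)$ is a connected manifold, whose tangent space at each
point is the null space of the Hessian of $\psi$. Suppose that a path $y(t)$ has initial
velocity in the Zariski tangent space of $Y_\xi$. Then
$\operatorname{dist}(\xi,E_{y(t)}^\perp)=O(t^2)$, so $\psi(y(t))=O(t^4)$. As the Hessian is
semidefinite, the velocity lies in its null space. Thus each Zariski tangent space of $Y_\xi$
has dimension at most the local dimension of $Y_\xi$, which proves (R1).

\subsection{Flags}

Consider a problem in class (B) for flags $V_{k_1}\subset\dotsb\subset V_{k_s}\subset\C^n$.
We encode each given flag by a chain of linear maps, as is usual in the theory of
quivers~\cite{DSW}. A Schubert condition on $V_k$ with respect to a flag $F_\bullet$ has the
form
\[
   \dim (V_k+F_j)/F_j\ \leq\ l_j\,,\qquad j=1,\dotsc,n-1\,,
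\]
with equality on the Schubert cell. For each such condition, replace $F_\bullet$ by linear
maps $g_j\colon\C^{n-j+1}\to\C^{n-j}$. Introduce unknown subspaces $K_j\subset\C^{n-j}$ of
dimension $l_j$, put $K_0:=V_k$, and impose the conditions $g_j(K_{j-1})\subset K_j$.

Let $E$ be the space of all the maps $g_j$ together with the forms defining the
hypersurfaces. Let $Y$ be the product of the flag manifold and the Grassmannians of all the
$K_j$, and let $E_y$ be the linear space of data for which $y$ is a solution. This subbundle
is invariant under a product of general linear groups that is transitive on $Y$.

General maps $g_j$ give a general flag $F_j:=\ker(g_j\dotsb g_1)$, and the chains giving a
fixed flag form an irreducible variety. For general data, each solution of the original
problem lies in the Schubert cells, by Kleiman's Theorem~\cite{Kl74}. It therefore extends
uniquely to a solution in $Y$, with $K_j=g_j\dotsb g_1(V_k)$. Every solution in $Y$ arises in
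this way, so the two problems have the same Galois group.

An element $\xi\in E^*$ consists of maps $\xi_j\colon\C^{n-j}\to\C^{n-j+1}$ and tensors
$\eta\in\Sym^d\C^n$. The scheme $Y_\xi$ is defined by the conditions
\[
   \im\xi_j\subset K_{j-1}\,,\qquad K_j\subset\ker\xi_j\,,\qquad \eta\in\Sym^dV_k\,.
\]
The last says that $V_k$ contains all $(d{-}1)$-fold contractions of $\eta$, and this
equivalence holds for subbundles over any base. So the conditions on the flag have the form
$V_k\supset B_k$ for fixed subspaces $B_k$, which we may take to increase with $k$. Choosing
the members of the flag from largest to smallest shows that such flags, if there are any,
form a tower of Grassmann bundles. The conditions on each $K_j$ with $j\geq1$ define a
Grassmannian or the empty set. This proves (R1).

\subsection{Spinor varieties}

Call a maximal isotropic subspace of a nondegenerate quadratic space $V$ of dimension $2m$ a
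\demph{Lagrangian}. Lagrangians form two families, and two of them lie in the same family
exactly when the dimension of their intersection is congruent to $m$ modulo $2$. Write
$\OG(V)$ for a chosen family. The members of $\OG(V)$ that meet a fixed Lagrangian in
dimension $k$, when there are any, form an orbit of a parabolic subgroup, of codimension
$\binom k2$. A Schubert cell of $\OG(n,2n)$ with respect to an isotropic flag
$F_1\subset\dotsb\subset F_{n-1}$ is specified by the numbers
\[
  \epsilon_j\ :=\ \dim (A\cap F_j)-\dim (A\cap F_{j-1})\ \in\ \{0,1\}\,,\qquad
  j=1,\dotsc,n-1\,.
\]
We rewrite a Schubert problem in terms of ranks of skew-symmetric forms and then construct a
ruling.\medskip

\noindent{\it Step 1. Replacing flags by Lagrangians.}
Put $V_0:=\C^{2n}$. For each Schubert condition, take quadratic spaces $V_1,\dotsc,V_{n-1}$
with $\dim V_j=2(n-j)$, and join $V_{j-1}$ to $V_j$ by an edge. This gives a star-shaped tree
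with center $V_0$. The data of our new problem are Lagrangians
$L_b\subset V_{j-1}\oplus V_j$, one for each edge $b$. The unknowns are Lagrangians
$A_v\in\OG(V_v)$, one for each vertex $v$. The conditions are
\begin{equation}\label{Eq:chain}
   \dim L_b\cap(A_{j-1}\oplus A_j)\ =\ k_b\ :=\ n-j+\epsilon_j\,,
\end{equation}
and $L_b$ varies in the family dictated by the parity of $k_b$. The incidence variety is
irreducible, as it is a bundle over $\prod_v\OG(V_v)$ whose fiber is a product of orbits of
connected groups.

A general $L_b$ in either family has $L_b\cap V_j=0$. Then $\ell_j:=L_b\cap V_{j-1}$ is an
isotropic line, and $L_b$ is the graph of a surjection $\ell_j^\perp\to V_j$ with kernel
$\ell_j$ that changes the sign of the form. A chain of these gives an isotropic flag with
identifications $F_j^\perp/F_j\simeq V_j$ and $F_j/F_{j-1}\simeq\ell_j$. The map from chains
to flags has irreducible fibers, as it is $SO(V_0)$-equivariant, its source is irreducible,
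and the stabilizer of a flag is connected.

Restrict further to the open set where $\ell_j\not\subset A_{j-1}$ whenever $\epsilon_j=0$.
The space $A_{j-1}\cap\ell_j^\perp$ has dimension $n-j+1$ if $\ell_j\subset A_{j-1}$, and
$n-j$ otherwise. So on this open set,~\eqref{Eq:chain} says that $A_j$ is the image of
$A_{j-1}\cap\ell_j^\perp$ and that $\ell_j\subset A_{j-1}$ exactly when $\epsilon_j=1$.
Equivalently, $A_j$ is the image of $A_0\cap F_j^\perp$ and $A_0$ lies in the Schubert cell.
Conversely, for $A_0$ in the cell, these images lie in the chosen families by parity. The new
incidence variety is thus birational to a pullback of the old one, and the Galois group is
unchanged.

Next, for each edge choose a vector space $T_b$ of dimension $0$ or $1$ so that
\[
   V_b\ :=\ V_{j-1}\oplus V_j\oplus(T_b\oplus T_b^*)
\]
satisfies $\frac12\dim V_b=k_b+2r_b$ with $r_b$ an integer. Note that $k_b\geq1$ and
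$r_b\geq1$. Replace $L_b$ by a Lagrangian $L_b'\subset V_b$ in the family $\OG(V_b)$ of
$A_{j-1}\oplus A_j\oplus T_b$, and replace~\eqref{Eq:chain} by
\begin{equation}\label{Eq:chain2}
   \dim L_b'\cap(A_{j-1}\oplus A_j\oplus T_b)\ =\ k_b\,.
\end{equation}
When $L_b'\cap T_b=0$, the space $L_b'\cap T_b^\perp$ maps isomorphically onto a Lagrangian
$L_b$ of $T_b^\perp/T_b=V_{j-1}\oplus V_j$, and~\eqref{Eq:chain2} is equivalent
to~\eqref{Eq:chain}. The map $L_b'\mapsto L_b$ is an affine bundle, so again the Galois group
is unchanged.\medskip

\noindent{\it Step 2. Passing to skew-symmetric forms.}
Write $V_v=Q_v\oplus Q_v^*$ with $Q_v\in\OG(V_v)$, and put
$Q_b:=Q_{j-1}\oplus Q_j\oplus T_b$. Graphs of skew-symmetric forms on $Q_v$ and on $Q_b$ give
dense charts of $\OG(V_v)$ and $\OG(V_b)$. Set
\[
   \widetilde E\ :=\ \bigoplus_b{\textstyle\bigwedge^2}Q_b^*\,,\qquad
   \calD\ :=\ \{\theta\in\widetilde E\mid\dim\ker\theta_b=k_b\mbox{ for all }b\}\,.
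\]
Embed $U:=\bigoplus_v\bigwedge^2Q_v^*$ in $\widetilde E$ by
$\alpha\mapsto(\alpha_{j-1}\oplus\alpha_j\oplus0)_b$. In the charts, $\alpha\in U$ is a
solution for the data $M\in\widetilde E$ exactly when $M-\alpha\in\calD$. So the incidence
variety becomes the sum map $\calD\times U\to\widetilde E$, which is the pullback of the
projection
\[
   \calD\ \longrightarrow\ E\ :=\ \widetilde E/U\,.
\]
Let $X\to E$ be the cover determined by this projection. Its Galois group is that of our
Schubert problem.

We claim that $\calD^\qf$ meets every ramification divisor of $X$. Let $I$ be the
normalization of the closure of the incidence variety~\eqref{Eq:chain2} in
$\prod_v\OG(V_v)\times\prod_b\OG(V_b)$. As $I$ is proper over $\prod_b\OG(V_b)$, a
ramification divisor of $X$ pulls back to a ramification divisor $R'$ of $I$ whose image meets
$\widetilde E$. The connected group $\prod_vSO(V_v)$ acts on $I$ and preserves $R'$, so $R'$
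surjects onto $\prod_v\OG(V_v)$. The locus where the intersection~\eqref{Eq:chain2} has
dimension at least $k_b+2$ has codimension $2k_b+1\geq3$, so it does not contain $R'$. Thus a
general point of $R'$ lies in $\calD\times U$, which proves the claim.\medskip

\noindent{\it Step 3. The ruling.}
Put $\overline Y:=\prod_b\Gr(k_b+r_b,Q_b)$. For $y=(J_b)\in\overline Y$, set
\[
   \widetilde E_y\ :=\ \{\theta\in\widetilde E\mid\theta_b|_{J_b}=0\mbox{ for all }b\}\,.
\]
Since $\dim Q_b=k_b+2r_b$, the kernel of a form vanishing on $J_b$ meets $J_b$ in dimension
at least $k_b$. So $\calD\cap\widetilde E_y$ is open in $\widetilde E_y$. For
$\theta\in\calD$ with kernels $K_b$, we have $\theta\in\widetilde E_y$ exactly when each
$J_b$ contains $K_b$ and $J_b/K_b$ is maximal isotropic in the symplectic space $Q_b/K_b$.
Hence
\[
   \overline Z\ :=\ \{(y,\theta)\in\overline Y\times\calD\mid\theta\in\widetilde E_y\}
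\]
is a bundle over $\calD$ with smooth irreducible fibers.

Let $Y\subset\overline Y$ be the open set where $\widetilde E_y\cap U=0$. The tangent space
of $\calD$ at $\theta$ is
\begin{equation}\label{Eq:tangent}
   T_\theta\calD\ =\ \{\eta\in\widetilde E\mid\eta_b|_{K_b}=0\mbox{ for all }b\}\,.
\end{equation}
For general $\theta$ it meets $U$ in $0$, as $\calD\to E$ is generically \'etale. It contains
$\widetilde E_y$ when $(y,\theta)\in\overline Z$, so $Y$ is nonempty. For $y\in Y$, let $E_y$
be the isomorphic image of $\widetilde E_y$ in $E$. Put
$Z:=\overline Z\cap(Y\times\calD^\qf)$, regarded as an open subset of the total space of
$\{E_y\}$. The projection $\gamma\colon Z\to\calD^\qf\subset X$ is smooth with connected
fibers.

An element of $E^*$ is a tuple of bivectors $\xi_b\in\bigwedge^2Q_b$ that annihilates $U$.
The scheme $Y_\xi$ is defined by $\xi_b\in\bigwedge^2J_b$, that is, by the condition that
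$J_b$ contain the image of $\xi_b\colon Q_b^*\to Q_b$. So $Y_\xi$ is an open subset of a
product of Grassmannians, and (R1) holds.

For (R2), let $\kappa\colon\calD\to\prod_b\Gr(k_b,Q_b)$ send $\theta$ to its kernels. This is
a fiber bundle with irreducible fibers. By~\eqref{Eq:tangent}, whether $\theta$ is a critical
point of $\calD\to E$ depends only on $\kappa(\theta)$. By Step~2, a ramification divisor $R$
therefore meets $\calD^\qf$ in a dense open subset of $\kappa^{-1}(R_0)$, for some prime
divisor $R_0$.

Let $y=(J_b)\in\overline Y$ be arbitrary. As $0<k_b<\dim J_b$, restriction from
$\prod_b\Gr(k_b,Q_b)$ to $\prod_b\Gr(k_b,J_b)$ is injective on Picard groups. So $R_0$
contains a point $(K_b)$ with $K_b\subset J_b$. Choosing symplectic forms on $Q_b/K_b$ for
which $J_b/K_b$ is isotropic gives a point $(y,\theta)\in\overline Z$ with
$\kappa(\theta)\in R_0$. Thus the preimage of $R_0$ in $\overline Z$, which is irreducible,
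surjects onto $\overline Y$. Its open subset $\gamma^{-1}(R)$ is then nonempty and dominates
$Y$. This proves (R2) and completes the proof of Proposition~\ref{P:ruled}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Symmetric Galois groups}\label{S:four}

\begin{proof}[Proof of Corollary~\ref{C:Fano}]
 Hashimoto and Kadets proved by a dimension count that the Galois group of a Fano problem is
 doubly transitive, except for cubic surfaces and intersections of two
 quadrics~\cite[\S4]{HK}. Apply Theorem~\ref{Th:Primitive}.
\end{proof}

Other problems can be settled by a dimension count alone. We combine
Theorem~\ref{Th:Primitive} with the irreducibility argument for double transitivity used
in~\cite{Ha79,SW15}.

\begin{lemma}\label{L:criterion}
 Consider a problem in class {\rm(A)}, {\rm(B)}, or {\rm(C)} on $G/P$. Suppose that for
 general data, each pair of distinct solutions lies in the dense $G$-orbit of
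 $G/P\times G/P$. Then the Galois group is the full symmetric group.
\end{lemma}

\begin{proof}
 Fix a pair in the dense orbit. The sections or forms vanishing at both points form a vector
 space. The flags for which both points satisfy a given Schubert condition form an
 intersection of two opposite Schubert varieties, which is irreducible when
 nonempty~\cite{Ri}. So the variety of data together with a pair of solutions in the dense
 orbit is irreducible. The Galois group is then doubly transitive, and
 Theorem~\ref{Th:Primitive} applies.
\end{proof}

\begin{corollary}\label{C:lines}
 Let $V\subset\P^n$ be a general complete intersection of $s\geq0$ hypersurfaces of degrees
 $d_j\geq2$. Let $L_i$ be general linear spaces of dimensions $n-1-a_i$, where $a_i\geq1$ and
 $\sum_j(d_j+1)+\sum_ia_i=2n-2$. If $\dim V\geq3$ and $\dim V\cap L_i\geq1$ for all $i$, then
 the Galois group of the lines on $V$ that meet every $L_i$ is the full symmetric group.
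\end{corollary}

\begin{proof}
 Suppose that for general data two solutions meet in a point, and that this point lies on
 $L_i$ exactly for $i\in J$. Pairs of incident lines depend on $3n-2$ parameters. Such a pair
 imposes $2d_j+1$ conditions on the $j$th hypersurface, $a_i+1$ conditions on $L_i$ for
 $i\in J$, and at least $2a_i$ for $i\notin J$. The number of conditions cannot exceed the
 number of parameters, and the point of intersection must exist. These requirements give
 \[
    s+\sum_{i\in J}(a_i-1)\ \geq\ n-2\qquad\mbox{and}\qquad
    s+\sum_{i\in J}(a_i+1)\ \leq\ n\,.
 \]
 So $|J|\leq1$. If $J=\varnothing$ then $\dim V\leq2$, and if $J=\{i\}$ then
 $\dim V\cap L_i=0$. Both are excluded, so Lemma~\ref{L:criterion} applies.
\end{proof}

When $s=0$, the problems excluded by the hypotheses have at most one solution. That case is
therefore the conjecture of~\cite{BMS15} over $\C$.

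\begin{corollary}\label{C:spinor}
 Let $F_l\subset\C^{2n}$ be general isotropic subspaces of dimensions $2\leq f_l<n$, where
 $\sum_l(n-f_l)=\binom n2$. Suppose that $\sum_{l\in J}(f_l-1)>\binom{|J|}2$ whenever
 $1\leq|J|\leq n-2$, as happens if every $f_l\geq n/2$. Then the Galois group of the members
 of $\OG(n,2n)$ that meet every $F_l$ nontrivially is the full symmetric group.
\end{corollary}

\begin{proof}
 Put $a_l:=n-f_l$. Suppose that for general data two distinct solutions $A,A'$ form a pair
 outside the dense orbit. Then $K:=A\cap A'$ has dimension $i$ with $2\leq i\leq n-2$, and
 such pairs depend on $2\binom n2-\binom i2$ parameters. Put $j:=n-i$ and
 $J:=\{l\mid F_l\cap K\neq0\}$.

 For $l\in J$, meeting $K$ imposes $a_l+j$ conditions on $F_l$. For $l\notin J$, the space
 $F_l$ contains an isotropic plane spanned by a vector of $A\smallsetminus K$ and a vector of
 $A'\smallsetminus K$. These planes depend on at most $2n-3$ parameters, and containing a
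 given one imposes $4n-3-2f_l$ conditions. So at least $2a_l$ conditions are imposed on
 $F_l$. Also, $K$ meets the general subspaces $F_l$ for $l\in J$, and isotropic $i$-planes
 form a homogeneous space of dimension $2ij+\binom i2$. Comparing conditions with parameters,
 first for the pair and then for $K$, gives
 \[
    \sum_{l\in J}(a_l-j)\ \geq\ \binom i2\qquad\mbox{and}\qquad
    \sum_{l\in J}(a_l+j)\ \leq\ 2ij+\binom i2\,.
 \]
 Hence $1\leq|J|\leq i$. As $a_l-j=i-f_l$, the first inequality yields
 \[
    \sum_{l\in J}(f_l-1)\ \leq\ |J|(i-1)-\binom i2\ =\ \binom{|J|}2-\binom{i-|J|}2\,,
 \]
 contrary to the hypothesis. So Lemma~\ref{L:criterion} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
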